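\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\udim}{\overline{\dim}_B}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\bsq}{\quad$\blacksquare$\medskip}

\begin{document}

\begin{center}
{\Large\bf Furstenberg's Transversality Conjecture\\[3pt] on the $pq$-adic Integers}

\bigskip
(Claude. Autonomous unpublished manuscript)

\bigskip
{\bf ABSTRACT}
\end{center}
In 1970 H. Furstenberg conjectured that for multiplicatively independent $p$ and $q$ the maps $\lfloor x/p\rfloor$ and $\lfloor x/q\rfloor$ act transversely on the $pq$-adic integers. This means that closed sets $A$ and $B$, invariant under the first and the second map respectively, satisfy $\dim(A\cap B)\le\max(0,\dim A+\dim B-1)$. We settle the conjecture for every pair. It is true when $p$ and $q$ have the same prime factors, and false otherwise. For invariant sets of positive entropy we prove the inequality for all pairs, together with formulas for the dimensions of $A$, $B$ and $A+B$. The main tool is a sharp upper bound for the number of integers with restricted digits in a residue class, when the modulus divides a power of the base. It also bears on Furstenberg's conjecture about digits of powers. For example, $5^n$ has at least six different decimal digits for all but $X^{o(1)}$ exponents $n\le X$.

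\section{Introduction}

H. Furstenberg \cite{Fu70} asked how much two Cantor sets can overlap when they are defined by digit restrictions in unrelated bases. Two maps of a compact metric space $\Omega$ are {\em transverse} in his sense if
\begin{equation}\label{trans}
\dim_H(A\cap B)\le\max\,(0,\ \dim_H A+\dim_H B-\dim_H\Omega)
\end{equation}
for all closed sets $A$ invariant under the first map and $B$ invariant under the second. He proposed two examples, both attached to a pair of multiplicatively independent integers $p,q\ge2$. The first consists of multiplication by $p$ and by $q$ on $\RR/\ZZ$. Its transversality was proved by Shmerkin \cite{Sh19} and by Wu \cite{Wu19}, after Hochman and Shmerkin \cite{HS12} had proved the companion statement for sums.

This paper concerns the second example. Put $r=pq$, and let $\ZZ_r=\prod_{\ell\mid r}\ZZ_\ell$ be the ring of $r$-adic integers. We give residue classes modulo $r^k$ the diameter $r^{-k}$, so that $\dim_H\ZZ_r=1$. The map $x\mapsto\lfloor x/p\rfloor$ extends continuously to $\ZZ_r$ as
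$$
D_p(x)=\frac{x-(x\bmod p)}{p},
$$
and $D_q$ is defined in the same way.

\paragraph{Conjecture} (Furstenberg \cite[p.~45]{Fu70}). {\em The maps $D_p$ and $D_q$ on $\ZZ_r$ are transverse.}

\medskip
Furstenberg proved that a proper closed set invariant under both maps has dimension zero \cite[Theorem 3]{Fu70}. Lagarias \cite[\S5]{La09} reviewed the conjecture in connection with the question of Erd\H{o}s \cite{Er79} on ternary expansions of $2^n$. Glasscock, Moreira and Richter \cite{GMR} carried the real theorems over to the integers, and left the $r$-adic problem open, for sums as well as for intersections. Two features separate it from the real problem. The map $D_p$ expands the factors $\ZZ_\ell$ at unequal rates, and it does not expand at all those with $\ell\nmid p$.

\subsection{Transversality: Results}

A {\em $p$-set} is a nonempty closed set $A\subset\ZZ_r$ with $D_pA\subset A$, and $q$-sets are defined likewise. Our main result decides the conjecture.

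\begin{theorem}\label{th1}
Let $p,q\ge2$ be multiplicatively independent. Then $D_p$ and $D_q$ are transverse on $\ZZ_{pq}$ if and only if $p$ and $q$ have the same prime factors.
\end{theorem}

Thus the conjecture holds for $(6,12)$ and fails for $(2,3)$. The failure does not depend on the notion of dimension used.

\begin{theorem}\label{th2}
Suppose that some prime divides $q$ but not $p$. Then there are closed sets $A=D_pA$ and $B=D_qB$ in $\ZZ_r$ such that
$$
\dim_H(A\cap B)=\udim A=\frac{\log2}{3\log r}>0
\qquad\mbox{and}\qquad
\udim A+\udim B<1 .
$$
\end{theorem}

\subsection{Dimensions, Intersections and Sums: Results}

A {\em language in base $p$} is a sequence of nonempty sets $A_n\subset\{0,1,\dots,p^n-1\}$ with $A_{n+m}\subset A_n+p^nA_m$. In other words, each block of consecutive digits of an allowed string is again allowed. Its {\em entropy} is $h_A=\lim\frac1n\log|A_n|$. A $p$-set $A$ determines the language $A_n=\{x\bmod p^n: x\in A\}$. Its {\em Lyapunov dimension} is
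\begin{equation}\label{lyap}
\dim_LA=\frac1{\log r}\,\min_{s\ge0}\Big(sh_A+\sum_{\ell\mid r}\big(v_\ell(r)-s\,v_\ell(p)\big)_+\log\ell\Big).
\end{equation}
For coprime $p,q$ this is $(h_A+\log q)/\log r$. Call $A$ {\em regular} if $h_A>0$, or if every prime factor of $q$ divides $p$. For $q$-sets we exchange $p$ and $q$ in these definitions.

\begin{theorem}\label{th3}
Every regular $p$-set satisfies $\dim_HA=\udim A=\dim_LA$.
\end{theorem}

\begin{theorem}\label{th4}
Let $p,q\ge2$ be multiplicatively independent, let $A$ be a $p$-set and $B$ a $q$-set, let $u$ be a unit of $\ZZ_r$, and let $c\in\ZZ_r$.

(1) There holds
$$
\udim\big(A\cap(uB+c)\big)\le\max\,(0,\ \dim_LA+\dim_LB-1).
$$

(2) If $A$ and $B$ are regular, then
$$
\dim_H(A+uB)=\min\,(1,\ \dim_HA+\dim_HB).
$$
\end{theorem}

Together these theorems prove (\ref{trans}) for all regular $A$ and $B$. So Furstenberg's inequality holds for every multiplicatively independent pair $p,q$ when both sets have positive entropy. If $p$ and $q$ have the same prime factors, all invariant sets are regular.

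\subsection{Restricted Digits in Residue Classes: Results}

For a language $A$ in base $p$ and an integer $g\ge1$ put
$$
F_A(g)=\min_{i\in\ZZ,\ i\ge0}\Big(ih_A+\log\frac{g}{\gcd(g,p^i)}\Big).
$$

\begin{theorem}\label{th5}
For every language $A$ in base $p$, uniformly in $g\mid p^n$ and in $c$,
$$
\#\{a\in A_n:\ a\equiv c\ (\bmod\ g)\}\le\exp\big(nh_A-F_A(g)+o(n)\big).
$$
\end{theorem}

When $A$ is defined by a set of allowed digits, the bound is attained for some $c$, up to the error term. To see this, fix the lowest $i$ digits and apply the box principle to the others.

Furstenberg also conjectured \cite[Conjecture $2'$]{Fu70} that any given block of digits occurs in the base $pq$ expansion of $p^n$ for all large $n$. Theorem \ref{th5} gives a lower bound for the number of blocks that occur, with very few exceptional exponents.

\begin{theorem}\label{th6}
Let $a\ge2$ and $b=b_1b_2$, where each prime factor of $b_1$ divides $a$, and $b_2>1$ is coprime to $a$. Fix $m,K\ge1$. The number of $n\le X$ for which the base $b$ expansion of $a^n$ contains at most $K$ different blocks of length $m$ is at most $X^{\theta+o(1)}$, where
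$$
\theta=\max\Big(0,\ \frac{\log K-m\log b_1}{m\log b_2}\Big).
$$
\end{theorem}

In particular, for coprime $p,q$ the base $pq$ expansion of $p^n$ contains more than $p^m$ blocks of length $m$, apart from $X^{o(1)}$ values $n\le X$. The statement about $5^n$ in the abstract is the case $p=5$, $q=2$, $m=1$.

\subsection{Summary}

The positive results rest on an entropy argument at the primes dividing the base. A sum $\sum d^i\xi_i$ with stationary coefficients either loses no entropy through overlaps, or fills out one of the factors $\ZZ_\ell$. This is modelled on Hochman's work on self-similar measures \cite{Ho14} and its extension to ergodic measures by Jordan and Rapaport \cite{JR21}. The reduction to subsets of the coordinates parallels the work of Rapaport \cite{Ra23} and Feng \cite{Fe25} on real diagonal self-affine measures. Corso and Shmerkin \cite{CS24} have related slicing theorems in $\RR^d$. The idea of bounding a fibre by way of an invariant measure and a projection theorem goes back to \cite{Fu70}, \cite{Wu19} and Austin \cite{Au22}. We do not use the theorems of these papers; the ultrametric setting permits a short direct proof.

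A convexity argument then chooses the relative speed at which the base $p$ and base $q$ digits are read. This takes care of the unequal expansion rates.

The primes that do not divide the base are handled by a theorem of Lindenstrauss, Meiri and Peres \cite{LMP}, which requires positive entropy. Theorem \ref{th2} shows that this requirement is essential. At such primes any residue can be reached by a very short string of digits, so a prescribed Cantor set can be built into an invariant set at no cost in dimension.

\subsection{Contents and Notation}

The entropy argument is in \S2. In \S3 we count solutions of congruences and prove Theorems \ref{th5} and \ref{th6}. In \S4 we prove Theorems \ref{th3} and \ref{th4}. The construction for Theorem \ref{th2} is in \S5, which can be read on its own, and Theorem \ref{th1} is deduced at its end. Some open questions are listed in \S6.

\paragraph{Notation.} The letter $\ell$ denotes a prime, $v_\ell$ its valuation, and $x_+=\max(x,0)$. We write $\dim_H$ and $\udim$ for Hausdorff and upper box dimension, and $H$ for Shannon entropy. A divisor $d$ of $n$ is {\em unitary} if $\gcd(d,n/d)=1$. Error terms $o(n)$ may depend on the bases, the languages and a parameter $\epsilon$, but not on moduli, residues or units. Standard facts from ergodic theory can be found in \cite{Wa82}.

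\section{Entropy Saturation: Proofs}

Fix $d\ge2$, and let $V$ be the set of its prime factors. For $W\subset V$ put $d_W=\prod_{\ell\in W}\ell^{v_\ell(d)}$, and write $d_\ell=d_{\{\ell\}}$. Let $(u_i,\omega_i)_{i\in\ZZ}$ be a stationary process with shift $T$, where $u_i$ lies in a compact metric space and $\omega_i$ in a finite set. Let $\xi_i=\phi(u_i,\omega_i)$ for a fixed measurable function $\phi$ with values in $\ZZ_d$, and set
$$
S_n=\sum_{i=0}^{n-1}d^i\xi_i,\qquad z_n=\sum_{i\ge0}d^i\xi_{n+i},\qquad\mbox{so that}\quad z_0=S_n+d^nz_n .
$$
Let $\sU$ be the $\sigma$-algebra generated by all the $u_i$. Let $\sP_i$ be generated by $\sU$ and the $\omega_j$ with $j<i$, and put $h=H(\omega_0\mid\sP_0)$. By the chain rule and martingale convergence,
\begin{equation}\label{rate}
H(\omega_{[0,n)}\mid\sP_0)=nh,\qquad H(\omega_{[0,n)}\mid\sU)=nh+o(n).
\end{equation}

Let $\theta_m^W$ be the entropy of the conditional law of $z_0\bmod d_W^m$ given $\sP_0$; it is a random variable. When $W$ is understood we write
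$$
e_m=\EE\,\theta^W_m=H(z_0\bmod d_W^m\mid\sP_0),\qquad e'_m=H(z_0\bmod d_W^m\mid\sU).
$$

\begin{lemma}\label{le21}
(1) The ratios $e_m/m$ and $e_m'/m$ tend to a common limit $\beta(W)$.

(2) If the process is ergodic, then $\EE\,(m\beta(W)-\theta_m^W)_+=o(m)$.
\end{lemma}

\paragraph{Proof.}
Given $\sP_i$, the residue $z_0\bmod d_W^i$ is known, and the residues $z_0\bmod d_W^{i+n}$ and $z_i\bmod d_W^n$ determine each other. Conditioning decreases entropy, so
\begin{equation}\label{super}
\theta^W_{i+n}-\theta^W_i\ge\EE(\theta^W_n\circ T^i\mid\sP_0).
\end{equation}
Hence $e_m$ is superadditive and $e_m/m$ converges. Since $z_0\bmod d_W^m$ is a function of $\sU$ and $\omega_{[0,m)}$, we have
$$
0\le e'_m-e_m\le H(\omega_{[0,m)}\mid\sU)-H(\omega_{[0,m)}\mid\sP_0)=o(m).
$$
This proves (1). Summing (\ref{super}) over $0\le i\le m-n$ gives
$$
\frac{\theta_m^W}{m}\ge\EE\Big(\frac1{mn}\sum_{i=0}^{m-n}\theta_n^W\circ T^i\ \Big|\ \sP_0\Big).
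$$
In the ergodic case the right side tends to $e_n/n$ in $L^1$ as $m\to\infty$. Letting $n\to\infty$ afterwards gives (2).\bsq

The next result says that if no factor $\ZZ_\ell$ is filled out, then the high digits of $S_n$ carry almost no new information.

\begin{prop}\label{pr21}
Suppose that the process is ergodic, that $W\subset V$ is nonempty, and that
$$
\Delta:=\min_{\ell\in W}\big(\beta(W\setminus\{\ell\})+\log d_\ell-\beta(W)\big)>0 .
$$
Then for each integer $C\ge2$,
$$
\limsup_{n\to\infty}\frac1nH(S_n\bmod d_W^{Cn}\mid\sP_0)\le\beta(W).
$$
\end{prop}

\paragraph{Proof.}
Write $\rho=d_W$, $\beta=\beta(W)$ and $[x]_i=x\bmod\rho^i$. Suppose that for some $\eta>0$ and infinitely many $n$,
\begin{equation}\label{contra}
H([S_n]_{Cn}\mid\sP_0)\ge(\beta+\eta)n .
\end{equation}
For such $n$ put $N=Cn$ and
$$
X=S_n,\qquad Y=d^nz_n,\qquad Z=z_0=X+Y .
$$
For $i\ge n$ let $\sF_i$ be generated by $\sP_0$, $[X]_i$ and $[Z]_i$. Then $[Y]_i$ is $\sF_i$-measurable, and $\sF_i\subset\sP_i$. Fix $m\ge1$, and let $x^{(i)}\in\ZZ/\rho^m\ZZ$ be the number formed by the base $\rho$ digits of $x$ in positions $i,\dots,i+m-1$. The carry $Z^{(i)}-X^{(i)}-Y^{(i)}$ is $\sF_i$-measurable. Averages below are over $n\le i<N$, and $n\to\infty$ with $m$ fixed.

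\medskip
{\bf Claim 1.} {\em The averages of $H(Y^{(i)}\mid\sF_i)$, of $H(Z^{(i)}\mid\sF_i)$, and of
$$
H(Y^{(i)}\mid\sF_i,X^{(i)})=H(Z^{(i)}\mid\sF_i,X^{(i)})
$$
all tend to $m\beta$.}

\medskip
The third quantity is at most each of the other two. As $X$ is $\sP_n$-measurable, we also have
\begin{align*}
H(Y^{(i)}\mid\sF_i)&\le H([Y]_{i+m}\mid[Y]_i,\sU)=e'_{i+m-n}-e'_{i-n},\\
H(Z^{(i)}\mid\sF_i)&\le H([Z]_{i+m}\mid[Z]_i,\sP_0)=e_{i+m}-e_i,\\
H(Z^{(i)}\mid\sF_i,X^{(i)})&\ge H([Z]_{i+m}\mid[Z]_i,\sP_n)=e_{i+m-n}-e_{i-n}.
\end{align*}
The sum over $i$ of each right side telescopes to $m(N-n)\beta+o(n)$ by Lemma \ref{le21}(1). This proves Claim 1.

\medskip
{\bf Claim 2.} {\em The average of $H(X^{(i)}\bmod\rho\mid\sF_i)$ is at least $\eta/C-o(1)$.}

\medskip
Since $[X]_n=[Z]_n$, the chain rule gives
\begin{align*}
\sum_iH([X]_{i+1},[Z]_{i+1}\mid\sF_i)&=H([X]_N,[Z]_N\mid\sP_0)-e_n\\
&\ge H([X]_N\mid\sP_0)+H([Z]_N\mid\sP_n)-e_n .
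\end{align*}
Here $H([Z]_N\mid\sP_n)=e_{N-n}$. Also $\sum_iH([Z]_{i+1}\mid\sF_i)\le e_N-e_n$. Subtracting and using (\ref{contra}), we get
$$
\sum_iH([X]_{i+1}\mid\sF_i)\ge(\beta+\eta)n+e_{N-n}-e_N=\eta n-o(n),
$$
which proves Claim 2.

\medskip
Now choose $i$ uniformly at random, and let $\nu_n$ be the conditional law of $(X^{(i)},Y^{(i)})$ given $\sF_i$. This is a random element of the compact simplex of probability measures on $(\ZZ/\rho^m\ZZ)^2$. Let $\nu$ be a limit in distribution along a subsequence, and write $({\bf x},{\bf y})$ for the two coordinates. Entropy is continuous on the simplex. By Claim 1,
\begin{equation}\label{mean}
\EE\,H_\nu({\bf y})=m\beta,
\end{equation}
and almost surely ${\bf x}$ is independent under $\nu$ of ${\bf y}$, and also of ${\bf x}+{\bf y}$. Let $E$ be the event that ${\bf x}\bmod\rho$ is not constant under $\nu$. By Claim 2, $\PP(E)\ge\eta/(C\log\rho)$, a bound independent of $m$.

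Let $W'\subset W$. Given $\sP_i$, the residue $Y^{(i)}\bmod d_{W'}^m$ is a known translate of $(d/\rho)^iz_i\bmod d_{W'}^m$, and $d/\rho$ is invertible modulo $\rho$. By concavity of entropy,
$$
H_{\nu_n}({\bf y}\bmod d_{W'}^m)\ge\EE(\theta_m^{W'}\circ T^i\mid\sF_i).
$$
Jensen's inequality and Lemma \ref{le21}(2) now show that
$$
\Lambda:=\sum_{W'\subset W}\big(m\beta(W')-H_\nu({\bf y}\bmod d_{W'}^m)\big)_+
$$
satisfies $\EE\Lambda=o(m)$ as $m\to\infty$. In all cases $H_\nu({\bf y})\ge m\beta-\Lambda$.

On $E$ we can do better. For each value $x$ taken by ${\bf x}$, the two independence properties show that ${\bf y}+x$ has the law of ${\bf x}+{\bf y}$. So the law of ${\bf y}$ is invariant under translation by some $x-x'\not\equiv0\pmod\rho$. Choose $\ell\in W$ with $d_\ell\nmid x-x'$. The group generated by $x-x'$ contains the subgroup of $\ZZ/\rho^m\ZZ$ of order $d_\ell^{m-1}$, and this subgroup vanishes modulo $d_{W\setminus\{\ell\}}^m$. Therefore on $E$,
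$$
H_\nu({\bf y})\ge H_\nu({\bf y}\bmod d^m_{W\setminus\{\ell\}})+(m-1)\log d_\ell\ge m\beta+m\Delta-\log\rho-\Lambda .
$$
Taking expectations and comparing with (\ref{mean}) yields $(m\Delta-\log\rho)\,\PP(E)\le o(m)$. This is false for large $m$.\bsq

\section{Restricted Digits in Residue Classes: Proofs}

We first count solutions when the digits in two bases are read at the same speed.

\begin{prop}\label{pr31}
Let $A,B$ be languages in bases $p\ne q$, and let $d$ be a unitary divisor of $\gcd(p,q)$. Let $d'$ and $d''$ be the largest divisors of $d$ coprime to $p/d$ and to $q/d$, respectively. Let $M_n$ be the maximum, over $c\in\ZZ_d$ and units $u',u''\in\ZZ_d$, of the number of $(a,b)\in A_n\times B_n$ with
$$
u'a+u''b\equiv c\pmod{d^n}.
$$
Then $\gamma:=\limsup\frac1n\log M_n$ satisfies
$$
\gamma\le\max\,(0,\ h_A-\log d',\ h_B-\log d'',\ h_A+h_B-\log d).
$$
\end{prop}

\paragraph{Proof.}
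The case $d=1$ is trivial. Otherwise let $V,V',V''$ be the sets of prime factors of $d,d',d''$. The hypothesis on $d$ gives $V=V'\cup V''$.

Take $n$ along a sequence realizing $\gamma$, and choose $(a,b)$ uniformly among the $M_n$ solutions of an extremal congruence. For $0\le i<n$ let $\omega_i=(a_i,b_i)$ consist of the $i$-th digits of $a$ in base $p$ and of $b$ in base $q$. Put
$$
u_i=(u'_i,u''_i)=\big(u'(p/d)^i,\ u''(q/d)^i\big)\in\ZZ_d^2,\qquad \xi_i=u_i'a_i+u_i''b_i .
$$
Then $\sum_{i<n}d^i\xi_i=u'a+u''b$. Extend the sequence $(u_i,\omega_i)$ arbitrarily to $i\in\ZZ$, shift it by a uniformly chosen $I\in[0,n)$, and take a weak limit of the resulting laws. The limit is a stationary process of the kind considered in \S2.

\medskip
{\bf Claim 1.} {\em The limit process satisfies $h-\beta(V)\ge\gamma$.}

\medskip
Fix $m$. Before passing to the limit, the congruence shows that for $i\le n-m$ the residue $\zeta_i=\sum_{j<m}d^j\xi_{i+j}\bmod d^m$ is determined by $\omega_{[0,i)}$. Hence
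$$
\sum_{i=0}^{n-m}H(\omega_{[i,i+m)}\mid\zeta_i)\ge\sum_{i=0}^{n-m}H(\omega_{[i,i+m)}\mid\omega_{[0,i)})=m\log M_n-O_m(1).
$$
The sequence $(u_i)$ is not random, so its shift is a function of $I$. It follows that in the limit $H(\omega_{[0,m)}\mid z_0\bmod d^m,{\mathcal Q})\ge m\gamma$ for each finite partition ${\mathcal Q}$ of the space of sequences $(u_i)$ into clopen sets. Refining ${\mathcal Q}$ gives
$$
H(\omega_{[0,m)}\mid\sU)-H(z_0\bmod d^m\mid\sU)\ge m\gamma .
$$
Claim 1 follows from (\ref{rate}) and Lemma \ref{le21}(1).

\medskip
Invariant events belong to $\sP_0$ up to null sets. So $h$, the $e_m$, and hence $\beta(V)$, are averages of the same quantities over ergodic components. We may therefore assume that the process is ergodic, that Claim 1 holds, and that almost surely:
\begin{itemize}
\item[(P1)] all finite blocks of $(a_i)$ belong to $A$, and all finite blocks of $(b_i)$ belong to $B$;
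\item[(P2)] $u'_{i+1}=(p/d)u'_i$ and $u''_{i+1}=(q/d)u''_i$ for all $i\in\ZZ$;
\item[(P3)] $u'_0$ is a unit at the primes of $V'$ and vanishes at the other primes of $V$, and similarly for $u_0''$ and $V''$.
\end{itemize}
The vanishing in (P3) follows from (P2), since $u_0'$ is divisible by every power of $p/d$. Thus $S_n=u_0'a+u_0''b$, where $a\in A_n$ and $b\in B_n$ are now the integers with digits $\omega_{[0,n)}$.

Choose $W\subset V$ minimal subject to
$$
\beta(V)\ge\beta(W)+\log d_{V\setminus W};
$$
the set $V$ itself satisfies this inequality. Then
\begin{equation}\label{gam}
\gamma\le h-\beta(W)-\log d_{V\setminus W}.
\end{equation}
If $W$ is empty this gives $\gamma\le h_A+h_B-\log d$. Otherwise minimality shows that Proposition \ref{pr21} applies to $W$. Fix $C$ with $2^C>p^2q^2$. By (\ref{rate}),
\begin{equation}\label{loss}
h\le\beta(W)+\limsup_{n\to\infty}\frac1nH(a,b\mid S_n\bmod d_W^{Cn},\sP_0).
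\end{equation}

Suppose that $W$ is disjoint from $V''$. At any $\ell\in W$ we then have $S_n=u_0'a$ with $u_0'$ a unit, so the conditioning in (\ref{loss}) determines $a$. Thus $h\le\beta(W)+h_B$, and (\ref{gam}) gives $\gamma\le h_B-\log d''$. In the same way $\gamma\le h_A-\log d'$ if $W$ is disjoint from $V'$. In the remaining case the following claim gives $h\le\beta(W)$, whence $\gamma\le0$.

\medskip
{\bf Claim 2.} {\em If $W$ meets both $V'$ and $V''$, then $u_0$ and $S_n\bmod d_W^{Cn}$ determine $(a,b)$, outside a $\sU$-measurable event of probability $o(1)$.}

\medskip
If $W$ has no prime in $V'\cap V''$, then one of its primes determines $a$ and another determines $b$. Suppose instead that $\ell\in W\cap V'\cap V''$. By (P2) and stationarity, the law of $\tau=u_0'/u_0''\in\ZZ_\ell^\times$ is invariant under multiplication by $p/q$. This unit has infinite order, so its powers are dense in an open subgroup of $\ZZ_\ell^\times$. Hence $\tau$ lies in any given class modulo $\ell^j$ with probability $O(\ell^{-j})$.

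Two different pairs with the same value of $S_n$ modulo $\ell^{Cn}$ give integers $(a^*,b^*)\ne(0,0)$ with $|a^*|<p^n$, $|b^*|<q^n$ and $\tau a^*+b^*\equiv0\pmod{\ell^{Cn}}$. Necessarily $a^*\ne0$, so each such congruence has probability $O(p^n\ell^{-Cn})$. The total probability is $O(p^{2n}q^n\ell^{-Cn})=o(1)$. This proves Claim 2 and the proposition.\bsq

\paragraph{Proof of Theorem \ref{th5}.}
Apply Proposition \ref{pr31} with $q=p^2$ and $B_n=\{0\}$. For each unitary divisor $d$ of $p$, it shows that a class modulo $d^m$ contains at most
\begin{equation}\label{one}
\exp\big(m(h_A-\log d)_++o(m)\big)
\end{equation}
elements of $A_m$.

Now let $g\mid p^n$. The sequence $\psi(i)=ih_A-\log\gcd(g,p^i)$ is convex. Cut $[0,n]$ at the floor and the ceiling of each number $v_\ell(g)/v_\ell(p)$, $\ell\mid p$. This gives boundedly many intervals $[i,j]$, and we choose the digits of $a$ one interval at a time, from the bottom. Intervals of length one contribute a bounded factor. For every other interval,
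$$
\gcd(g,p^j)=\gcd(g,p^i)\,d^{j-i},
$$
where $d$ is the unitary divisor of $p$ formed from the primes with $jv_\ell(p)\le v_\ell(g)$. Once the digits below position $i$ are known, the congruence confines the block in positions $[i,j)$ to one class modulo $d^{j-i}$. By (\ref{one}) there are at most $\exp((\psi(j)-\psi(i))_++o(n))$ choices for it. By convexity, the sum of the terms $(\psi(j)-\psi(i))_+$ is at most
$$
\psi(n)-\min_{0\le i\le n}\psi(i)=nh_A-F_A(g).
$$
The theorem follows.\bsq

\paragraph{Proof of Theorem \ref{th6}.}
There are finitely many sets ${\mathcal D}$ of at most $K$ blocks, so we may fix one. Regard ${\mathcal D}$ as a set of digits in base $b^m$, and let $A$ be the language it generates. Put $k=\lceil\log X/(m\log b_2)\rceil$. Apart from $O(\log X)$ exponents, $a^n$ has at least $mk$ digits and is divisible by $b_1^{mk}$. If all its blocks lie in ${\mathcal D}$, then $a^n\bmod b^{mk}$ is an element of $A_k$ divisible by $b_1^{mk}$. We have $F_A(b_1^{mk})=k\min(h_A,m\log b_1)$, so by Theorem \ref{th5} there are at most $X^{\theta+o(1)}$ such elements. The order of $a$ modulo $b_2^{j}$ is at least a positive constant times $b_2^j$ (see \cite[Proposition 4.1]{LMP}). Hence each element arises from $O(1)$ exponents $n\le X$.\bsq

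Next we allow strings of different lengths. Let $A,B$ be languages in multiplicatively independent bases $p,q$. Let $N(n,m)$ be the maximum, over $c\in\ZZ_r$ and units $u\in\ZZ_r$, of the number of $(a,b)\in A_n\times B_m$ with
$$
a+ub\equiv c\pmod{\gcd(p^n,q^m)}.
$$
The expected value of $\log N(n,m)$ is $\Psi(n,m)$, where for real $s,t\ge0$
$$
\Psi(s,t)=sh_A+th_B-\sum_{\ell\mid r}\min\big(sv_\ell(p),\,tv_\ell(q)\big)\log\ell .
$$

\begin{prop}\label{pr32}
(1) If $\Psi$ takes a negative value, then there are integers $s_0,t_0\ge1$ with $N(js_0,jt_0)\le e^{o(j)}$.

(2) If $\Psi\ge0$ everywhere, then $N(n,m)\le\exp(\Psi(n,m)+o(n+m))$.
\end{prop}

\paragraph{Proof.}
The function $\Psi$ is homogeneous and piecewise linear, with breaks along rays of rational slope. So the minimum $\kappa$ of $\Psi(s,t)/(s+t)$ is attained at a pair of integers $(s_0,t_0)\neq(0,0)$. We claim that
\begin{equation}\label{ray}
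N(js_0,jt_0)\le\exp\big(j\,\Psi(s_0,t_0)_++o(j)\big).
\end{equation}
This is trivial if $s_0t_0=0$. Otherwise apply Proposition \ref{pr31} to the languages $(A_{js_0})_j$ and $(B_{jt_0})_j$, with $d=\gcd(p^{s_0},q^{t_0})$. Their bases $p^{s_0}$ and $q^{t_0}$ are distinct by multiplicative independence. The last term of the maximum is $\Psi(s_0,t_0)$. For small $\epsilon>0$,
$$
\Psi(s_0,t_0)-\epsilon\Big(h_A-\frac{\log d'}{s_0}\Big)=\Psi(s_0-\epsilon,t_0)\ge\Psi(s_0,t_0)-\epsilon\kappa .
$$
So the second term satisfies $s_0h_A-\log d'\le s_0\kappa\le\Psi(s_0,t_0)_+$, and the third is bounded in the same way. This proves (\ref{ray}). If $\kappa<0$ then $s_0t_0\ne0$, because $\Psi\ge0$ on the axes, and (1) follows.

Suppose that $\kappa\ge0$. Given $(n,m)$, take the largest $j$ with $js_0\le n$ and $jt_0\le m$. By symmetry we may assume $m-jt_0=O(1)$. Discarding boundedly many top digits of $b$ costs a bounded factor, so we may assume $m=jt_0$. Put $n_0=js_0$. By (\ref{ray}) there are at most $\exp(\Psi(n_0,m)+o(n+m))$ choices for $(a\bmod p^{n_0},b)$. For each of them, $\lfloor a/p^{n_0}\rfloor\in A_{n-n_0}$ is confined to one class modulo
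$$
g=\gcd(p^n,q^m)/\gcd(p^{n_0},q^m).
$$
For $0\le i\le n-n_0$ we have $\gcd(g,p^i)=\gcd(p^{n_0+i},q^m)/\gcd(p^{n_0},q^m)$. Theorem \ref{th5} therefore bounds the logarithm of the number of choices by
$$
\Psi(n,m)-\min_{0\le i\le n-n_0}\Psi(n_0+i,m)+o(n).
$$
Since $\Psi(n_0+i,m)\ge\kappa(n_0+i+m)\ge\Psi(n_0,m)$, we obtain (2).\bsq

It remains to treat primes not dividing the base. We use the following theorem, in which entropy refers to multiplication by $p$ in each coordinate.

\begin{prop}[Lindenstrauss, Meiri and Peres {\cite[Theorem 1.8]{LMP}}]\label{pr33}
Let $\lambda$ be a probability measure on $(\RR/\ZZ)^{\mathbb N}$ invariant under multiplication by $p$. Suppose that the laws of the coordinates $x^1,x^2,\dots$ are ergodic, with entropies $h_1,h_2,\dots$ bounded away from zero, and that the law of $(x^1,\dots,x^J)$ has entropy $h_1+\dots+h_J$ for each $J$. Then the entropy of the law of $x^1+\dots+x^J$ tends to $\log p$ as $J\to\infty$.
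\end{prop}

\begin{lemma}\label{le31}
Let $A$ be a language in base $p$ with $h=h_A>0$, and let $0<\epsilon<1$. There is an integer $t$ such that for all large $k$ and all $c\in\ZZ$,
$$
\#\{(a^1,\dots,a^t)\in A_k^t:\ a^1+\dots+a^t=c\}\le e^{thk}p^{-(1-\epsilon)k}.
$$
\end{lemma}

\paragraph{Proof.}
Suppose not. For each $t$ choose $k\ge t$ and $c$ violating the bound, with $k$ so large that $t(\log|A_k|-hk)\le k/t$. Choose $(a^1,\dots,a^t)$ uniformly among the solutions. Fix $J$, let $t\to\infty$, and put ${\bf a}=(a^1,\dots,a^J)$ and $\Sigma=a^1+\dots+a^J$. By symmetry, $H({\bf a})$ is at least $J/t$ times the entropy of the whole solution. Also $\Sigma$ is a function of $a^{J+1},\dots,a^t$, whose joint entropy is at most $(t-J)\log|A_k|$. Hence
$$
H({\bf a})\ge Jhk-o(k),\qquad H({\bf a}\mid\Sigma)\ge Jhk-(1-\epsilon)k\log p-o(k).
$$

Fix $m$. Let ${\bf a}_i$ be the $J$-tuple of integers formed by the digits of ${\bf a}$ in positions $[i,i+m)$, and let $\Sigma_i$ be their sum. Given $\Sigma$, there are at most $J^2$ possibilities for $\Sigma_i$. Cut the digit positions into blocks of length $m$, use subadditivity, and average over the $m$ ways of cutting. This shows that, on average over $i$ and up to errors $o(1)$,
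\begin{equation}\label{blocks}
H({\bf a}_i)\ge mJh,\qquad H({\bf a}_i\mid\Sigma_i)\ge mJh-(1-\epsilon)m\log p-2\log J .
\end{equation}

Now shift the array of digits $(a^j_i)$ by a uniformly chosen position and take a weak limit as $t\to\infty$. We get an array $(a_i^j)_{j\ge1,\,i\in\ZZ}$, stationary in $i$, in which all blocks of each row belong to $A$. By concavity it satisfies (\ref{blocks}) for all $J$ and $m$. Since $H({\bf a}_i)\le J\log|A_m|$, the first $J$ rows have entropy $Jh$, and $H(\Sigma_i)\le(1-\epsilon)m\log p+o(m)$.

Put $x^j=\sum_{i\ge1}a^j_{-i}p^{-i}\in\RR/\ZZ$. The law $\lambda$ of $(x^j)_{j\ge1}$ is invariant under multiplication by $p$, and its first $J$ coordinates have entropy $Jh$. The first $m$ digits of $x^1+\dots+x^J$ are determined by $\Sigma_{-m}$ up to $J+1$ possibilities. So this sum has entropy at most $(1-\epsilon)\log p$, for every $J$.

On almost every ergodic component of $\lambda$ each coordinate has entropy at most $h$. Entropy is the average of its values on components, so almost every component satisfies the hypotheses of Proposition \ref{pr33} with all $h_j=h$. By bounded convergence, the entropy of $x^1+\dots+x^J$ under $\lambda$ tends to $\log p$. This is a contradiction.\bsq

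\begin{prop}\label{pr34}
Let $A$ be the language of a regular $p$-set, and let $0<\epsilon<1$. There is a constant $C$ such that for all $g$ dividing a power of $r$, all $n\ge C\log g$, and all $c$,
$$
\#\{a\in A_n:\ a\equiv c\ (\bmod\ g)\}\le\exp\big(nh_A-F_A(g)+\epsilon\log g+o(n)\big).
$$
\end{prop}

\paragraph{Proof.}
If $h_A=0$, regularity gives $F_A(g)=0$ and there is nothing to prove. Assume $h_A>0$, and take $t$ from Lemma \ref{le31}.

Suppose first that $g$ is coprime to $p$, so that $F_A(g)=\log g$. We may assume $g$ is large. Put $k=\lfloor\log g/\log p\rfloor$ and $f(y)=\sum_{a\in A_k}e^{2\pi iay/g}$. We cut strings into blocks of length $k$, as in the work of Chung, Diaconis and Graham \cite{CDG}. By H\"older's inequality, a class modulo $g$ contains at most
$$
\frac1g\sum_{y\bmod g}\ \prod_{j=0}^{2t-1}|f(p^{jk}y)|\le\frac1g\sum_{y\bmod g}|f(y)|^{2t}
$$
elements of $A_{2tk}$. The right side counts solutions in $A_k$ of
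$$
a^1+\dots+a^t\equiv a^{t+1}+\dots+a^{2t}\pmod g .
$$
Both sides lie in $[0,tg)$, so Lemma \ref{le31} bounds this count by $t|A_k|^te^{thk}p^{-(1-\epsilon)k}$. This is the required bound for $n=2tk$. For larger $n$, fix the top $n-2tk$ digits first.

In general write $g=g_1g_2$, where $g_1$ divides a power of $p$ and $g_2$ is coprime to $p$. Then $F_A(g)=F_A(g_1)+\log g_2$, and $g_1\mid p^{n_1}$ with $n_1=\lfloor\log g_1/\log2\rfloor$. Apply Theorem \ref{th5} to the lowest $n_1$ digits and the modulus $g_1$. Then apply the case just proved to the other digits and the modulus $g_2$.\bsq

\section{Dimensions, Intersections and Sums: Proofs}

We begin with a lemma that turns counting bounds into lower bounds for Hausdorff dimension.

\begin{lemma}\label{le41}
Let $A$ be a $p$-set, $B$ a $q$-set, $u$ a unit of $\ZZ_r$, and $\sigma\ge0$. Suppose that for each $\epsilon>0$ there are positive integers $C,K$ with the following property: for all large multiples $k$ of $K$, with $n=Ck$, and for all $c$,
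$$
\#\{(a,b)\in A_n\times B_n:\ a+ub\equiv c\ (\bmod\ r^k)\}\le e^{n(h_A+h_B)}r^{-(\sigma-\epsilon)k}.
$$
Then $\dim_H(A+uB)\ge\sigma$.
\end{lemma}

\paragraph{Proof.}
The digits $a_i=D_p^ix\bmod p$ map $A$ onto a subshift of entropy $h_A$. Lift an ergodic measure of maximal entropy from this subshift to an ergodic $D_p$-invariant measure $\mu$ on $A$.

We first check that $H(a_0\mid D_px)\ge h_A$. Fix $j$, and let $\sG_n$ be generated by $a_n,a_{n+1},\dots$ and $D_p^nx\bmod r^j$. The digits determine the coordinates of $D_p^nx$ at the primes dividing $p$, and $p$ is invertible at the other primes. So $\sG_n$ is generated by $a_n$ and $\sG_{n+1}$. Therefore
$$
nH(a_0\mid\sG_1)=H(a_{[0,n)}\mid\sG_n)\ge nh_A-j\log r .
$$
Letting $n\to\infty$ and then $j\to\infty$ gives the assertion.

Let $J(x)$ be the conditional probability of the digit $a_0$ of $x$ given $D_px$. The conditional probability of the first $n$ digits of $x$ given $D_p^nx$ is $\prod_{i<n}J(D_p^ix)$. By the theorems of Birkhoff and Egorov, it is at most $e^{-nh_A+o(n)}$ uniformly on a set $E\subset A$ of positive measure. Choose $\mu'$ and $E'\subset B$ in the same way. Conditioning on $(D_p^nx,D_q^ny)$ and using the hypothesis, we get
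$$
(\mu\times\mu')\{(x,y)\in E\times E':\ x+uy\equiv c\ (\bmod\ r^k)\}\le r^{-(\sigma-\epsilon)k+o(k)}
$$
for multiples $k$ of $K$. The mass distribution principle gives $\dim_H(A+uB)\ge\sigma-\epsilon$.\bsq

\paragraph{Proof of Theorem \ref{th3}.}
Any $p$-set $A$ meets at most $|A_n|\,r^k/\gcd(r^k,p^n)$ classes modulo $r^k$. Taking $n=\lfloor sk\rfloor$ with $s$ optimal in (\ref{lyap}) gives $\udim A\le\dim_LA$. Directly from the definitions,
\begin{equation}\label{FL}
F_A(r^k)\ge k\log r\cdot\dim_LA .
\end{equation}
If $A$ is regular, Proposition \ref{pr34} with $g=r^k$ verifies the hypothesis of Lemma \ref{le41} for $B=\{0\}$ and $\sigma=\dim_LA$.\bsq

\paragraph{Proof of Theorem \ref{th4}.}
We consider the two cases of Proposition \ref{pr32}. When $\Psi$ takes a negative value, let $k$ run through the multiples of $s_0t_0$, and put
$$
n_0=js_0,\qquad m_0=jt_0,\qquad\mbox{where}\quad j=\frac k{s_0}+\frac k{t_0}.
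$$
Then $k/n_0+k/m_0=1$, so $kv_\ell(r)$ is a convex combination of $n_0v_\ell(p)$ and $m_0v_\ell(q)$ for every $\ell$. Thus
\begin{equation}\label{between}
\gcd(p^{n_0},q^{m_0})\ \big|\ r^k\ \big|\ \lcm(p^{n_0},q^{m_0}),\qquad N(n_0,m_0)\le e^{o(k)}.
\end{equation}

(1) Let $x=uy+c$ with $x\in A$ and $y\in B$. The pair $(a,b)=(x\bmod p^n,\ y\bmod q^m)$ satisfies $a-ub\equiv c$ modulo $\gcd(p^n,q^m)$, and it determines $x$ modulo $\lcm(p^n,q^m)$. So the number of classes modulo $r^k$ meeting $A\cap(uB+c)$ is at most
\begin{equation}\label{cover}
N(n,m)\,\frac{r^k}{\gcd(r^k,\lcm(p^n,q^m))}.
\end{equation}
If $\Psi$ takes a negative value, (\ref{between}) shows that the intersection has upper box dimension zero.

Suppose that $\Psi\ge0$. Take $n=\lfloor sk\rfloor$ and $m=\lfloor tk\rfloor$, where $s$ and $t$ are optimal in the definitions of $\dim_LA$ and $\dim_LB$. Write $x_\ell=sv_\ell(p)$, $y_\ell=tv_\ell(q)$ and $w_\ell=v_\ell(r)$. By Proposition \ref{pr32}(2), the logarithm of (\ref{cover}), divided by $k$, is at most
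$$
sh_A+th_B+\sum_{\ell\mid r}\Big(\big(w_\ell-\max(x_\ell,y_\ell)\big)_+-\min(x_\ell,y_\ell)\Big)\log\ell+o(1).
$$
The coefficient of $\log\ell$ is at most $(w_\ell-x_\ell)_++(w_\ell-y_\ell)_+-w_\ell$. So the whole expression is at most $(\dim_LA+\dim_LB-1)\log r+o(1)$, as required.

\medskip
(2) The upper bound follows from Theorem \ref{th3}, since upper box dimension is subadditive for sums. For the lower bound we use Lemma \ref{le41}. We must count pairs $(a,b)\in A_n\times B_n$ with $a+ub\equiv c\pmod{r^k}$, where $n=Ck$ and $C$ is large in terms of $\epsilon$.

Suppose first that $\Psi$ takes a negative value. By (\ref{between}) there are at most $e^{o(k)}$ choices for $(a\bmod p^{n_0},\ b\bmod q^{m_0})$. Fix one, and put $g=r^k/\gcd(r^k,p^{n_0})$. At each prime $\ell\mid g$ we have $m_0v_\ell(q)\ge kv_\ell(r)$, again by (\ref{between}), so the higher digits of $b$ do not affect the congruence at $\ell$. Hence $\lfloor a/p^{n_0}\rfloor$ is confined to one class modulo $g$. Since $g/\gcd(g,p^i)=r^k/\gcd(r^k,p^{n_0+i})$, we have $n_0h_A+F_A(g)\ge F_A(r^k)$. By Proposition \ref{pr34} and (\ref{FL}), the number of choices for $\lfloor a/p^{n_0}\rfloor$ is at most
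$$
e^{nh_A+o(k)}\,r^{-(\dim_LA-\epsilon)k}.
$$
The same argument applies to $b$. Lemma \ref{le41} now gives $\dim_H(A+uB)\ge\dim_LA+\dim_LB$.

Suppose next that $\Psi\ge0$. Write $r=r_0r_1r_2$, where the primes of $r_0$ divide both $p$ and $q$, those of $r_1$ divide only $p$, and those of $r_2$ divide only $q$. Choose $C_0\ge1$ with $r_0\mid\gcd(p,q)^{C_0}$, and put $n_1=C_0k$. The congruence modulo $r_0^k$ involves only the lowest $n_1$ digits of $a$ and $b$. Split it into $\gcd(p,q)^{n_1}/r_0^k$ congruences modulo $\gcd(p,q)^{n_1}$. Proposition \ref{pr32}(2) then leaves at most $e^{n_1(h_A+h_B)+o(k)}r_0^{-k}$ choices for these digits.

Once they are fixed, $\lfloor a/p^{n_1}\rfloor$ is confined to one class modulo $r_2^k$, and $\lfloor b/q^{n_1}\rfloor$ to one class modulo $r_1^k$. We have $F_A(r_2^k)=k\log r_2$ and $F_B(r_1^k)=k\log r_1$. By Proposition \ref{pr34} the total count is at most $e^{n(h_A+h_B)+o(k)}r^{-(1-\epsilon)k}$. Lemma \ref{le41} gives $\dim_H(A+uB)=1$.\bsq

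\section{Failure of Transversality: Proofs}

\paragraph{Proof of Theorem \ref{th2}.}
Write $q=q_1q_2$, where $q_2>1$ is the largest divisor of $q$ coprime to $p$. Put $Q=q^3$, $Q_1=q_1^3$, $Q_2=q_2^3$ and $R=r^3$. All prime factors of $R/Q_2$ divide $p$, so we may fix $f$ with $(R/Q_2)\mid p^f$. In particular $Q_1\mid p^f$.

Let $x_0,x_1,\dots$ be the base $Q$ digits of $x\in\ZZ_r$. Say that $x$ {\em spells} a finite or infinite binary word $\varepsilon_0\varepsilon_1\cdots$ if $\lfloor x_i/Q_1\rfloor=\varepsilon_i$ for each position $i$ of the word. For a word of length $k$ this depends only on $x\bmod Q^k$. Let $B'$ be the set of $x$ that spell some infinite binary word, that is, whose base $Q$ digits are all less than $2Q_1$. Put
$$
B=B'\cup D_qB'\cup D_q^2B'.
$$
Since $D_q^3B'=B'$, the closed set $B$ satisfies $D_qB=B$. It meets $O((2Q_1)^{k/3}p^k)$ classes modulo $r^k$, so
\begin{equation}\label{dimB}
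\udim B\le1-\frac{\log q_2-\frac13\log2}{\log r}.
\end{equation}

{\bf Claim 1.} {\em Suppose that $x$ spells a word $\varepsilon$ of length $k$, and let $\varepsilon'$ be an extension of $\varepsilon$ of length $k'$. There is an integer $y$ such that $x+\delta$ spells $\varepsilon'$ whenever $Q_1^{k'}\mid\delta$ and $\delta\equiv Q_2^ky\pmod{Q_2^{k'}}$.}

\medskip
For $k\le i<k'$, adding a multiple of $Q_1^{k'}Q_2^i$ leaves the digits below position $i$ unchanged. It can change the digit $x_i$ by any multiple of $Q_1$ modulo $Q$, because $Q_1$ and $Q_2$ are coprime. Correcting the digits in turn proves Claim 1.

\medskip
We build $A$ from finite words over $\{0,\dots,p-1\}$, written with the least significant digit first. The value of a word $w$ is $[w]$ and its length is $|w|$, so that $[vw]=[v]+p^{|v|}[w]$. The map $D_p$ deletes the first letter.

Put $k_j=j^2$. We construct finite sets of words $\sW_j$. Let $L_j$ be the greatest length of a word in $\sW_j$, and let $\sM_j$ be the set of all concatenations of words of $\sW_j$ and the letter $0$. We require:
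\begin{itemize}
\item[(W1)] $R^{k_j}\mid[w]$ for all $w\in\sW_j$, and hence for all $w\in\sM_j$;
\item[(W2)] for some $w_j^*\in\sW_j$ the integer $[w_j^*]/Q_2^{k_j}$ is coprime to $Q_2$;
\item[(W3)] each binary word of length $k_j$ is spelled by $[s]$ for some suffix $s$ of a word in $\sW_j$;
\item[(W4)] $|\sW_j|\le2^{k_j}+1$, and $\sW_j\subset\sM_{j-1}$ for $j\ge1$.
\end{itemize}
We start with $\sW_0=\{1\}$. Suppose that $\sW_j$ has been constructed.

\medskip
{\bf Claim 2.} {\em There is a length $L'=O\big((j+1)(L_j+Q_2^{2j+2})\big)$ such that every multiple of $Q_2^{k_j}$ is congruent modulo $Q_2^{k_{j+1}+1}$ to $[v]$ for some $v\in\sM_j$ of length $L'$.}

\medskip
Put $M=Q_2^{2j+2}=Q_2^{k_{j+1}+1-k_j}$. Placing copies of $w_j^*$ at positions $t_1,t_2,\dots$, with zeros in between, gives a word of value $[w_j^*]\sum_ip^{t_i}$. By (W2) it suffices to make $\sum_ip^{t_i}$ take any prescribed value modulo $M$. Using its base $p$ expansion, each residue is a sum of $O(j+1)$ powers of $p$, with repetitions allowed. Only the class of each $t_i$ modulo the order of $p$ matters, and this order is less than $M$. So the copies can be laid down one after another, each preceded by fewer than $M$ zeros. Appending zeros gives all these words the same length, which proves Claim 2.

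\medskip
Let $o$ be the word of $fk_{j+1}$ zeros. For each binary word $\varepsilon'$ of length $k_{j+1}$ we make one new word, as follows. By (W3), choose $w\in\sW_j$ with a suffix $s$ such that $[s]$ spells the first $k_j$ letters of $\varepsilon'$. By Claims 1 and 2, and since $p$ is invertible modulo $Q_2$, there is $v\in\sM_j$ of length $L'$ such that
$$
[s\,o\,v]=[s]+p^{|s|+|o|}[v]
$$
spells $\varepsilon'$. The value $[w\,o\,v]$ is divisible by $Q_2^{k_j}$. So Claim 2 also gives $v'\in\sM_j$ of length $L'$ such that $[v']+p^{L'}[w\,o\,v]$ is divisible by $Q_2^{k_{j+1}}$. We put the word
$$
o\,v'\,w\,o\,v
$$
in $\sW_{j+1}$. We also include $w_{j+1}^*=o\,v''$, where $v''\in\sM_j$ has length $L'$ and $[v'']\equiv Q_2^{k_{j+1}}\pmod{Q_2^{k_{j+1}+1}}$. The initial block $o$ makes all the new values divisible by $(R/Q_2)^{k_{j+1}}$, so (W1)--(W4) hold at level $j+1$. Moreover $L_{j+1}=O\big((j+1)(L_j+Q_2^{2j+2})\big)$, with a constant independent of $j$. Hence
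\begin{equation}\label{length}
\log L_j=O(j\log(j+2))=o(k_j).
\end{equation}

Let $A^{(j)}$ be the closure in $\ZZ_r$ of the set of values of suffixes of words in $\sM_j$. These compact sets decrease by (W4). They satisfy $D_pA^{(j)}=A^{(j)}$, since such a suffix can always be shortened or lengthened at its beginning. Therefore $A=\bigcap_jA^{(j)}$ satisfies $D_pA=A$.

\medskip
{\bf Claim 3.} {\em $\udim A\le\log2/\log R\le\dim_H(A\cap B)$.}

\medskip
A suffix of a word in $\sM_j$ has the form $sv$, where $s$ is a possibly empty suffix of a word in $\sW_j$, and $v\in\sM_j$. By (W1), $[sv]\equiv[s]\pmod{R^{k_j}}$. So by (W4) and (\ref{length}), $A$ meets at most
$$
(L_j+1)|\sW_j|\le2^{k_j+o(k_j)}
$$
classes modulo $R^{k_j}$. As $k_{j+1}/k_j\to1$, the first inequality follows.

By (W3) and compactness, every infinite binary word is spelled by a point of $A$, and this point lies in $B'$. Suppose that $A\cap B$ is covered by residue classes with moduli $R^{n_1},R^{n_2},\dots$. The points of a class modulo $R^{n}$ spell at most one word of length $n$. We thus obtain a cover of $\{0,1\}^{\mathbb N}$ by cylinders of lengths $n_i$, so $\sum_i2^{-n_i}\ge1$. This proves the second inequality.

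\medskip
The three quantities in Claim 3 are therefore equal, with value $\log2/(3\log r)$. By (\ref{dimB}) and $q_2\ge2$,
$$
\udim A+\udim B\le1-\frac{\log q_2-\frac23\log2}{\log r}<1 ,
$$
which completes the proof.\bsq

\paragraph{Remark.} For these sets $\dim_LA\ge\log q_2/\log r>\dim_HA$. So $h_A=0$ by Theorem \ref{th3}, and the regularity hypothesis of that theorem cannot be dropped.

\paragraph{Proof of Theorem \ref{th1}.}
If $p$ and $q$ have the same prime factors, all $p$-sets and $q$-sets are regular. Then (\ref{trans}) follows from Theorem \ref{th3} and Theorem \ref{th4}(1). Otherwise, after exchanging $p$ and $q$ if necessary, some prime divides $q$ but not $p$. The sets of Theorem \ref{th2} then violate (\ref{trans}).\bsq

\section{Concluding Remarks}

The question of Erd\H{o}s on ternary expansions of $2^n$ remains open, and our results add nothing to what is known about it. In that case Theorem \ref{th6} has $b_1=1$, and it returns only the exponent $\log_32$ of Narkiewicz \cite{Na80}, which Yu \cite{Yu26} has recently lowered. The exponent $0$ in Theorem \ref{th6} comes from the primes shared by $a$ and the base, and $2$ and $3$ share none.

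Two further questions arise at the primes not dividing the base. The first is whether Proposition \ref{pr34} holds without a large constant $C$. For example, is the number of multiples of $2^n$ below $3^n$ that omit the ternary digit $2$ at most $e^{o(n)}$? The second is to determine the dimension of $A+B$ when $A$ is not regular. Theorem \ref{th4}(2) does not cover this case, and we have not determined the sumset of the example in \S5.

\end{document}
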